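\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Kl}{Kl}
\def\A{\mathbb A}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\o{\mathfrak o}
\def\p{\mathfrak p}
\def\G{\widetilde G}
\def\HH{\mathcal H}
\def\CC{\mathcal C}
\def\LL{\mathcal L}
\def\nn{\mathsf n}
\def\ww{\mathsf w}
\def\aa{\mathsf a}
\def\1{\mathbf 1}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

\title{Beyond endoscopy for the symmetric cube}
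\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a number field containing the cube roots of unity. We prove that the Kuznetsov formula for $\GL_2$, weighted by the symmetric cube $L$-function at $s$, equals the Kuznetsov formula for the six-fold cover of $\SL_2$, weighted by the standard $L$-function at $2s-\frac12$, up to a term built from Dirichlet series of Gau{\ss} sums. It follows that the former continues to $\Re(s)>\frac78$, with a residue at $s=1$ given by the sextic theta representations. From this residue we recover the dihedral forms of order three. This carries out the ``beyond endoscopy'' proposal of Langlands and Sarnak for the symmetric cube over $F$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The poles of $L$-functions are expected to reveal where an automorphic representation comes from. If $\pi$ is tempered and $\rho$ is a representation of the $L$-group, then $L(s,\pi,\rho)$ should have a pole at $s=1$ exactly when the parameter of $\pi$ fixes a vector of $\rho$. Langlands~\cite{Lan} proposed to turn this into an approach to functoriality, by inserting the $L$-function in a trace formula and finding the pole on the geometric side. In the version due to Sarnak~\cite{Sar}, one takes $\rho=\Sym^k$ and the Kuznetsov formula for $\GL_2$, and there are two tasks:
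\begin{enumerate}
\item[(A)] use the geometric side to continue the spectral average of $L(s,\pi,\rho)$ past the line $\Re(s)=1$, and compute its residue at $s=1$,
\item[(B)] deduce from this residue which $\pi$ have a pole.
\end{enumerate}
For $k=1$ this was done in~\cite{Sar}, and for $k=2$ by Venkatesh~\cite{Ven}, who recovered the dihedral forms. These two cases have since been studied with the Arthur-Selberg trace formula~\cite{Alt,Che}, and from the point of view of functional equations~\cite{Sak,DW}.

The case $k=3$ has remained open, and the obstacle is easy to describe. One has to evaluate the spectral average of the sum of $\lambda_\pi(n^3)$ over $n$ of norm about $X$, with an error $o(X)$. The Kloosterman sums that arise have moduli $c$ of norm $X^{3/2}$, and Weil's bound gives $X^{7/4+\epsilon}$. Poisson summation in $n$ leads to the complete sums
\begin{equation}\label{complete}
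\sum_{n \bmod c}\ \sideset{}{^*}\sum_{x \bmod c} e\left(\frac{n^3x+\bar x+3mn}{c}\right),
\end{equation}
and square-root cancellation in these only gives $X^{3/2+\epsilon}$. Thus one needs substantial cancellation in the sum over $c$. To the best of our knowledge, the strongest result is the bound $X^{5/4}$ of Herman~\cite{Her}, over $\Q(\sqrt{-3})$ and for a cubic central character. For that character the sums degenerate and no pole is expected. Herman notes that the central characters which allow a pole lead to sums that he cannot treat.

In this paper we carry out (A) and (B) for $k=3$, over any number field $F$ containing the cube roots of unity, with arbitrary level and central character. The main observation is that~(\ref{complete}) is a Kloosterman sum on the \emph{six-fold cover} of $\SL_2$, and that the dual variable $m$ indexes a Hecke operator on this cover.

We normalise the symmetric cube as $\Ad^3=\Sym^3\otimes\det^{-1}$; all other twists are obtained by twisting $\pi$. Fix a central character $\omega$, a large finite set of places $S$, and a Schwartz function $f$ on $\GL_2(F_S)$. Let $J_\pi(f)=\sum_u W(\pi(f)u)\overline{W(u)}$ be the weight of $\pi$ in the Kuznetsov formula, where $W$ is the Whittaker coefficient and $u$ runs over an orthonormal basis of vectors unramified outside $S$. Put
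$$I(s,f)=\int L^S(s,\pi,\Ad^3)J_\pi(f)\,d\pi,$$
the integral being over the cuspidal and continuous spectrum with central character $\omega$.

\begin{theorem}[Theorem~\ref{Thm1}]
There is an explicit transfer $f\mapsto f'_s$ to test functions on the six-fold cover of $\SL_2(F_S)$ such that, for $\Re(s)>3$,
$$I(s,f)=\int L^S(2s-\tfrac12,\sigma\otimes\omega)J_\sigma(f'_s)\,d\sigma+L^S(4s,\omega^2)Z(s,f).$$
Here $\sigma$ runs over the genuine automorphic spectrum of the cover. The function $Z(s,f)$ is a finite combination of products of two Dirichlet series of Gau{\ss} sums, and is holomorphic for $\Re(s)>\frac34$.
\end{theorem}

The right hand side only involves $L$-functions of degree two, and the point $s=1$ has become the point $\frac32$. The only $\sigma$ with a pole there are theta representations. Write $J_\omega$ for the sum of the $J_\sigma$ over the theta representations attached to $\omega$ (see Section~\ref{Meta}). It is zero unless $\omega^2=1$.

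\begin{theorem}[Theorem~\ref{Thm2}]
The function $I(s,f)$ is holomorphic for $\Re(s)>\frac78$, apart from at most a simple pole at $s=1$ with residue
$$r(f)=\tfrac12\zeta^S(2)\Res_{s=1}\zeta^S(s)\cdot J_\omega(f'_1).$$
If $a_\pi(\mathfrak n)$ are the coefficients of $L^S(s,\pi,\Ad^3)$ and $V\in C_c^\infty(\R_{>0})$ has integral $1$, then
\begin{equation}\label{limit}
\sum_{\mathfrak n}V\left(\frac{N\mathfrak n}X\right)\int a_\pi(\mathfrak n)J_\pi(f)\,d\pi=r(f)X+O(X^{\frac78+\epsilon}).
\end{equation}
\end{theorem}

This is (A). In Theorem~\ref{Thm3} we deduce (B): a cuspidal $\pi$ can only have a pole if it is induced from a cubic character of a quadratic extension.

\begin{remark}
(1) The continuation and the poles of an individual symmetric cube $L$-function are known by other methods~\cite{BGH,KS}, as was the case for the symmetric square before~\cite{Ven}. We do not use these results. What is new is the identity of trace formulae, the formula for the residue, and the solution of (A) and (B) that they provide.

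(2) The global inputs for (A) are Flicker's Shimura correspondence~\cite{Fli}, Kubota's Eisenstein series, and the classical exponent $\frac14$ towards the Ramanujan conjecture for $\GL_2$. The last one is responsible for the number $\frac78$.

(3) The cover only exists when $F$ contains the cube roots of unity, and the problem over $\Q$ remains open.
\end{remark}

The proof consists of one Poisson summation, a fundamental lemma for all Hecke operators on the cover, and a smooth transfer. It is essential to use the true coefficients $a_\pi(n)$ rather than $\lambda_\pi(n^3)$. Indeed, modulo higher prime powers the phase in~(\ref{complete}) has one critical point while a Kloosterman sum has two, and the missing term is supplied by the higher covariants of the binary cubic form.

Some of our ingredients have precedents. Duke and Iwaniec~\cite{DI} related cubic exponential sums to Kloosterman sums twisted by a cubic character, and our Lemma~\ref{finite} is a relative of their identity. That identity was combined with the three-fold cover by Mao-Rallis~\cite{MR} and Livn\'e-Patterson~\cite{LP}, and Herman~\cite{Her} suggested that the latter work should be relevant to the symmetric cube. Links between covering groups and the symmetric cube also appear in~\cite{BGH,GRS}. Recently Huang and S\"odergren~\cite{HS} evaluated the first moment of $L(\frac12,\pi,\Sym^3)$ in the spectral aspect. They use the same expansion of $a_\pi(n)$, and they move a cubic phase from the analytic to the arithmetic side, a device going back to~\cite{CI} which we also need. They then apply Poisson summation in $m$, whereas we sum over $c$ spectrally.

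\section{Notations and preliminaries}
Throughout, $F$ is a number field containing the cube roots of unity, so that its infinite places are complex. We identify $\mu_6(F)$ with $\mu_6(\C)$. Fix a non-trivial character $\psi$ of $\A/F$ and a character $\omega$ of $\A^\times/F^\times\R_{>0}$. The set $S$ contains the infinite places, those above $6$, and those where $\psi$ or $\omega$ ramifies, and the ring $\o_S$ of $S$-integers is principal. For $v\notin S$ we write $\o$, $\p$, $\varpi$, $q$ for the integers of $F_v$, the maximal ideal, a uniformiser and the size of the residue field. Additive measures are self-dual. Outside $S$, the other Haar measures give volume $1$ to the integral points. Schwartz functions on a variety are understood in the algebraic sense; at a finite place they are locally constant with compact support.

\subsection{Symbols and Gau{\ss} sums}
Let $(a,b)$ be the sextic Hilbert symbol of $F_v$. It is bimultiplicative and antisymmetric, $(a,-a)=1$, and $(a,b)^3$ is the quadratic symbol. Let $\gamma(t)$ be the Weil index~\cite{Wei} of $\psi(tx^2)$. It depends only on the square class of $t$, and
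$$\gamma(-t)=\gamma(t)^{-1},\qquad\gamma(1)\gamma(ab)=\gamma(a)\gamma(b)(a,b)^3.$$
Both $(a,b)$ and $\gamma(t)$ satisfy the product formula, and outside $S$ they are trivial on units.

For $v\notin S$, $\chi(u)=(\varpi,u)$ is a character of order $6$ of $\F_q^\times$. If $v(p)=1$ we put
$$g_j(p)=q^{-\frac12}\sum_{u\in\F_q^\times}\chi^j(u)\psi(u/p).$$
Then $g_j(pu)=\chi^j(u)g_j(p)$, $g_3(p)=\gamma(p)$ and $g_1(p)g_{-1}(p)=\chi(-1)$. Writing $\tau(\nu)$ for the Gau{\ss} sum of a character $\nu$ of $\F_q^\times$, with $\tau(1)=-1$, the Hasse-Davenport relations read
\begin{equation}\label{HD}
\tau(\nu)\tau(\nu\chi^3)=\bar\nu(4)\tau(\nu^2)\tau(\chi^3),\qquad\tau(\nu)\tau(\nu\chi^2)\tau(\nu\chi^4)=q\bar\nu(27)\tau(\nu^3).
\end{equation}
The first one, for $\nu=\chi^{\pm1}$, gives
\begin{equation}\label{g2}
g_{\pm2}(p)^2=g_{\pm1}(4p)/\gamma(p).
\end{equation}

\subsection{The Kuznetsov formula for $\GL_2$}
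Let $\nn(x)=\mat1x{}1$ and $\bar\nn(x)=\mat1{}x1$. For a local or global test function $f$ define
$$f^\psi(g)=\int f(\nn(x)g)\psi(x)\,dx,\qquad B_f(n,c)=\frac{|c|}{|n|^{3/2}}\int f^\psi\left(\mat{}{-n^2/c}{c/n}{}\nn(y)\right)\psi(y)\,dy.$$
The matrix here has determinant $n$, and multiplying it by a scalar $z$ changes $(n,c)$ to $(z^2n,z^3c)$. Integrate the automorphic kernel of a global $f$ at $(\nn(x),\nn(y))$ against $\psi(y-x)$ over $(\A/F)^2$. The Bruhat decomposition gives
\begin{equation}\label{KGL2}
\int J_\pi(f)\,d\pi=\int_{\A^\times}f^\psi(z)\omega(z)\,d^\times z+\int_{\A^\times/F^\times}\sum_{n,c\in F^\times}B_f(z^2n,z^3c)\omega(z)\,d^\times z.
\end{equation}
We write $\hat B(y,c)=\int B(n,c)\psi(ny)\,dn$.

For $v\notin S$ let $h_j$ be $q^{-j/2}$ times the indicator of the integral matrices whose determinant has valuation $j$. It acts by $\sum_{i=0}^j\alpha^i\beta^{j-i}$ on a representation with Satake parameters $\alpha,\beta$. Classically, the covariants of the binary cubic form are a free module, with basis $1$ and the covariant of degree $3$ and order $3$, over the polynomial ring generated by the covariants of degree and order $(1,3)$, $(2,2)$ and $(4,0)$. After removing the discriminant, there remains one covariant of degree $i$ and order $3i-2l$ for each $0\le l\le i$ with $l\ne1$. Therefore, if
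\begin{equation}\label{basic}
b_v(g)=\sum_{i\ge0}\ \sum_{0\le l\le i,\ l\ne1}h_{3i-2l}(\varpi^{i-l}g),
\end{equation}
then $b_v|\det|^s$ acts by $L_v(s,\pi,\Ad^3)/L_v(4s,\omega^2)$.

\subsection{The six-fold cover}
For $g=\mat abcd$ put $X(g)=c$ if $c\neq0$, and $X(g)=d$ otherwise. Kubota's group~\cite{Kub} is $\G_v=\SL_2(F_v)\times\mu_6$, with the cocycle
$$(g,h)\mapsto\left(X(gh)/X(g),\ X(gh)/X(h)\right).$$
Write $[g]=(g,1)$, $\ww_t=\mat{}{-1/t}t{}$ and $\aa_t=\left[\operatorname{diag}(1/t,t)\right]$. We identify $\nn(x)$ and $\bar\nn(x)$ with $[\nn(x)]$ and $[\bar\nn(x)]$. From the cocycle we get $\nn(x)[g]\nn(y)=[\nn(x)g\nn(y)]$ and
\begin{equation}\label{rel}
\aa_t[\ww_r]=(\ww_{tr},(r,t)),\qquad\nn(b/d)\,\aa_d\,\bar\nn(c/d)=\left(\mat abcd,(c/d,d)\right)\quad(cd\ne0).
\end{equation}
For $v\notin S$, the elements $\nn(x),\bar\nn(x)$ with $x\in\o$ generate a copy $K_v$ of $\SL_2(\o)$. It contains $(g,(c,d))$ if $0<|c|<1$, and $[g]$ otherwise. The group $\SL_2(F)$ embeds in the adelic cover $\G$ by $g\mapsto\prod_v[g]_v$.

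Automorphic forms are genuine, that is $u(g,\zeta)=\zeta u([g])$, and test functions satisfy $\phi(g,\zeta)=\zeta^{-1}\phi([g])$. Define $\phi^\psi$ as before, and for $\delta\in\{0,1\}$ put
$$O_\delta(\phi,t)=\int\phi^\psi([\ww_t]\nn(y))\psi(\delta y)\,dy,\qquad O=O_1.$$
The automorphic kernel $K_\phi$ of a global test function satisfies
\begin{equation}\label{Kcover}
\iint_{(\A/F)^2}K_\phi(\nn(x),\nn(y))\psi(\delta y-x)\,dx\,dy=\delta\sum_\pm\phi^\psi([\pm1])+\sum_{t\in F^\times}O_\delta(\phi,t).
\end{equation}

The spherical Hecke algebra at $v\notin S$ is generated by the self-adjoint function $T$ supported on $\mu_6K_v\aa_{\varpi^3}K_v$ with $T(\aa_r)=q^{-3}\gamma(r)$ for $v(r)=\pm3$. Define $T_k$ in this algebra by
\begin{equation}\label{Tk}
\sum_{k\in\mathbb Z}T_kX^k=\frac{1-q^{-1}X^2}{1-TX+X^2}.
\end{equation}
If $T$ acts on $\sigma_v$ by $\lambda_v$, we set
$$L_v(w,\sigma\otimes\omega)=\left(1-\lambda_v\omega(\varpi)q^{-w}+\omega(\varpi)^2q^{-2w}\right)^{-1}.$$

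The centre of the torus of $\G_v$ is generated by $\mu_6$ and the $\aa_{a^3}$. We call a character $\eta$ of $F_v^\times$ an \emph{exponent} of an irreducible representation $\sigma_v$ if $\sigma_v$ can be realised in functions satisfying
\begin{equation}\label{exponent}
u(\nn(x)\aa_{a^3}g)=|a|^{-3}\gamma(1)\gamma(a)^{-1}\eta(a)u(g).
\end{equation}
If $\sigma_v$ is unramified then $\lambda_v=\eta(\varpi)+\eta(\varpi)^{-1}$ (see Remark~\ref{Satake}).

\subsection{Auxiliary lemmas}
\subsubsection{An identity over finite fields}
\begin{lemma}\label{finite}
Let $e$ be the non-trivial additive character of $\F_q$ used to define $\tau$. Then
$$\sum_{n\in\F_q}\sum_{x\in\F_q^\times}e\left(4(n^3x+x^{-1}+3n)\right)=\frac q{\tau(\chi^3)}\sum_{d\in\F_q^\times}\chi(d)e(d+2+d^{-1}).$$
\end{lemma}
\begin{proof}
For $u\in\F_q^\times$ let $E_1(u)$ be the left hand side with $e(u\,\cdot)$ in place of $e$, and let $E_2(u)=\chi^3(u)\sum_d\chi(d)e(u(d+1)^2/d)$. It is enough to show, for every character $\nu$, that
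$$\sum_u\nu(u)E_1(u)=M(\nu),\qquad\sum_u\nu(u)E_2(u)=\frac{\tau(\chi^3)}qM(\nu),$$
where $M(\nu)=\bar\nu(-4)\tau(\bar\nu)\tau(\nu\chi^2)\tau(\nu\chi^4)$.

In the first sum, $n=0$ contributes $-(q-1)\1_{\nu=1}$. For $n\ne0$, the variables $y_1=4un^3x$, $y_2=4u/x$, $y_3=12un$ run once over $(\F_q^\times)^3$, and $108u=y_3^3/(y_1y_2)$. So the sum is
$$\bar\nu(108)\tau(\nu^3)\tau(\bar\nu)^2-(q-1)\1_{\nu=1}.$$
For $\nu\ne1$ this is $M(\nu)$, by~(\ref{HD}) and $\tau(\nu)\tau(\bar\nu)=q\nu(-1)$. For $\nu=1$ it is $-q=M(1)$.

Put $\mu=\nu\chi^3$. In the second sum, $d=-1$ contributes $(q-1)\chi(-1)\1_{\mu=1}$. The other terms give a Jacobi sum:
$$\tau(\mu)\sum_{d\ne0,-1}\chi\mu(d)\bar\mu^2(1+d)=q^{-1}\tau(\mu)\tau(\bar\mu^2)\tau(\chi\mu)\tau(\bar\chi\mu).$$
This evaluation is valid because $\chi\mu$ and $\bar\mu^2$ are not both trivial. For $\mu\ne1$,~(\ref{HD}) gives $\tau(\mu)\tau(\bar\mu^2)=\bar\nu(-4)\tau(\bar\nu)\tau(\chi^3)$, and the claim follows. For $\mu=1$ both sides of the claim equal $q\chi(-1)$.
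\end{proof}

\begin{remark}
For $q=7$ and $e(x)=\exp(4\pi ix/7)$, both sides are approximately $-2.58-1.24i$.
\end{remark}

\subsubsection{Stationary phase}
\begin{lemma}\label{SP}
Let $P$ be analytic near $0\in F_v^r$, with leading term $Q=x^2$ if $r=1$, and $Q=-(x^2+xy+y^2)$ if $r=2$. For $h$ smooth and supported near $0$,
$$\int h\,\psi(P/u)=h^*(u)\times\begin{cases}|u/2|^{\frac12}\gamma(u)&\text{if }r=1,\\|3|^{-\frac12}|u|&\text{if }r=2,\end{cases}$$
where $h^*$ is smooth on $F_v$, $h^*(0)=h(0)$, and the derivatives of $h^*$ are bounded by seminorms of $h$. If $v\notin S$, $P$ has integral coefficients and $h$ is the indicator of $\p\times\dots\times\p$, then $h^*=1$ on $\p^2$.
\end{lemma}
\begin{proof}
The Morse lemma reduces us to $P=Q$. Weil's formula then gives the result with $h^*(u)=\int\hat h\,\psi(-uQ^*)$, where $Q^*$ is the dual form. For $r=2$ the Weil index is $1$, because $Q$ splits over $F$.
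\end{proof}

\subsubsection{Functions on the big cell}
Fix $\alpha\in C_c^\infty(F_v)$ with $\int\alpha=\int\alpha\psi=1$. For $\Phi$ on $F_v^\times$, let $\phi[\Phi]$ be the test function supported on the big cell with value $\alpha(x)\alpha(y)\Phi(t)$ at $[\nn(x)\ww_t\nn(y)]$. Thus $O_\delta(\phi[\Phi],t)=\Phi(t)$. We use the same notation over $F_S$.

\begin{lemma}\label{bigcell}
The norm $\|\phi[\Phi]\|_{3/2}^{3/2}$ is a constant multiple of $\int|\Phi(t)|^{3/2}|t|^2d^\times t$. If $v$ is complex, each left or right derivative of $\phi[\Phi]$ is a sum of functions $\alpha_1(x)\alpha_2(y)D\Phi(t)$, with $D$ in the algebra generated by $t^{-2}$, $t\partial_t$ and their conjugates. If $v$ is finite, and $\Phi$ is invariant under an open subgroup $U$ and vanishes for $|t|<\epsilon$, then $\phi[\Phi]$ is bi-invariant under an open subgroup depending only on $U$ and $\epsilon$.
\end{lemma}
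\begin{proof}
The Haar measure is a multiple of $|t|^2dx\,d^\times t\,dy$. Right multiplication by $\bar\nn(e)$ sends $(x,t,y)$ to
$$\left(x-\frac e{t^2(1+ey)},\ t(1+ey),\ \frac y{1+ey}\right).$$
The cocycle is trivial here for small $e$, since $1+ey$ is then a sixth power. The action of the Borel subgroup is evident, and the left action is symmetric to the right one.
\end{proof}

\section{The metaplectic spectrum}\label{Meta}
Let $\HH$ be the space of genuine functions in $L^2(\SL_2(F)\backslash\G)$ fixed by $K_v$ for all $v\notin S$, with the regular representation $R$ of $\G_S$. For each of the finitely many Hecke characters $\eta$ unramified outside $S$ with $\eta^2=1$, let $\Theta_\eta\subset\HH$ be the subspace on which $T$ acts by $\eta(\varpi)(q^{1/2}+q^{-1/2})$ for all $v\notin S$. Its constituents are the \emph{theta representations} attached to $\eta$. Let $\HH_0$ be the orthogonal complement of all the $\Theta_\eta$.

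\subsection{The Shimura correspondence}
We use the following results of Flicker~\cite[\S5]{Fli} on the six-fold cover of $\GL_2$. Each irreducible genuine representation $\tilde\pi_v$ corresponds to a representation $\pi_v$ of $\GL_2(F_v)$, which determines it. Twisting $\tilde\pi_v$ by $\nu$ twists $\pi_v$ by $\nu^6$. If $\pi_v$ is square-integrable then so is $\tilde\pi_v$. If $\tilde\pi_v$ is a constituent of a principal series, and $[\operatorname{diag}(a^6,b^6)]$ acts on the inducing data by $\mu_1(a)\mu_2(b)$, then $\pi_v$ is a constituent of the principal series attached to $(\mu_1,\mu_2)$. Finally, if $\tilde\pi$ is unitary and cuspidal, then $\bigotimes\pi_v$ is either cuspidal, or a constituent of the representation induced from $(\mu|\cdot|^{1/2},\mu|\cdot|^{-1/2})$ for a unitary Hecke character $\mu$.

\begin{proposition}\label{spectrum}
\begin{enumerate}
\item Every exponent of a representation in the spectral decomposition of $\HH$ has modulus $|\cdot|^e$ with $|e|\le\frac12$.
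\item On $\HH_0$ we have $\|T\|\le q^{1/4}+q^{-1/4}$ for all $v\notin S$.
\item At a given finite place, the theta representations have finitely many local components.
\end{enumerate}
\end{proposition}
\begin{proof}
The continuous spectrum is unitarily induced, and the Eisenstein series only have poles in the positive chamber where the square of the exponent is $|\cdot|^{\pm1}$~\cite{Kub,KP}. Hence the residual representations are theta representations, and all the claims hold for the non-cuspidal spectrum.

Let $\sigma$ be cuspidal. The space of cusp forms on the cover of $\GL_2(\A)$ is induced from that of $\G$. So $\sigma$ is a quotient of the space of restrictions to $\G$ of the forms in some unitary cuspidal $\tilde\pi$. The scalars $[a^3]$, $a\in\A^\times$, commute with $\G$ and with each other. By Fourier expansion along them, we may assume that they act on this quotient through a unitary automorphic character. Now $[\operatorname{diag}(a^6,1)]$ equals $[a^3]\aa_{a^{-3}}$ up to Hilbert symbols. Comparing Jacquet modules and using the product formulae, we find a unitary Hecke character $\nu$ such that every exponent of $\sigma_v$ is $\nu_v/\mu_1$ or $\nu_v/\mu_2$. This proves (1).

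Suppose that $\bigotimes\pi_v$ is cuspidal. For $v\notin S$ the representation $\sigma_v$ is not square-integrable, so $\pi_v$ is a principal series and $|e|\le\frac14$ by~\cite{GJ}. In the other case the exponents are $\eta_v|\cdot|^{\pm1/2}$, with $\eta=\nu/\mu$. Since $\lambda_v$ is real we have $\eta^2=1$, so $\sigma$ is a theta representation. This proves (2). In this last case $\pi_v$ is a twist of the trivial or of the Steinberg representation. As $F_v^\times$ has finitely many characters modulo sixth powers, there are finitely many possibilities for $\tilde\pi_v$ up to twist. Each has finite length as a representation of $\G_v$, whence (3).
\end{proof}

\subsection{A larger space of test functions}
\begin{lemma}\label{gap}
For $\phi\in C_c(\G_S)$ we have $\|R(\phi)\|\ll\|\phi\|_{3/2}$.
\end{lemma}
\begin{proof}
We follow~\cite{CHH}. It suffices to treat an irreducible $\sigma$ occurring in $\HH$. By Proposition~\ref{spectrum}~(1) and~(\ref{exponent}), the $K$-finite matrix coefficients of $\sigma_v$ are $O(|t|^{-5/6+\epsilon})$ at $\aa_t$ for $|t|\ge1$. Hence those of $\sigma$ lie in $L^{5/2}(\G_S)$. With $\phi_n=(\phi^**\phi)^{*n}$, the spectral theorem and H\"older's inequality give
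$$\|\sigma(\phi)\|^2=\sup_{u\ K\text{-finite}}\lim_{n\to\infty}\langle\sigma(\phi_n)u,u\rangle^{1/n}\le\limsup_{n\to\infty}\|\phi_n\|_{5/3}^{1/n}.$$
On $\SL_2(F_v)$ we have the Kunze-Stein inclusion $L^{12/7}*L^2\subset L^2$~\cite{Cow,Neb}. Interpolation with $L^1*L^1\subset L^1$ gives $L^{3/2}*L^{5/3}\subset L^{5/3}$. This passes to finite covers, and to products by Minkowski's inequality. So the right hand side above is $O(\|\phi\|_{3/2}^2)$.
\end{proof}

Let $\CC$ be the space of smooth test functions on $\G_S$ which are bi-invariant under an open subgroup at the finite places, and whose two-sided derivatives all lie in $L^{3/2}$. Fix such a level, and let $\Delta=1-\sum X_i^2$ for a basis $(X_i)$ of the Lie algebra at infinity. Since $\A/F$ is compact, Sobolev's lemma provides an integer $N$ and $\xi_0,\xi_1\in\HH$ such that
$$\int_{\A/F}u(\nn(x))\psi(-\delta x)\,dx=\langle\Delta^Nu,\xi_\delta\rangle$$
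for all smooth $u$ of this level. For a bounded operator $A$ on $\HH$ commuting with $R$, put
$$\mathcal J_\delta(\phi;A)=\langle R(\Delta^N*\phi*\Delta^N)A\xi_\delta,\xi_1\rangle.$$
By Lemma~\ref{gap} this is defined for $\phi\in\CC$, and is bounded by $\|A\|$ times a seminorm of $\phi$. If $\phi$ is Schwartz and $A$ is a Hecke operator, it is the left hand side of~(\ref{Kcover}) for $\phi\otimes A$. If $A$ acts on each $\sigma$ by a scalar $A(\sigma)$, then $\mathcal J_1(\phi;A)$ is what we denoted by $\int A(\sigma)J_\sigma(\phi)\,d\sigma$ in the introduction. We write $J_\eta(\phi)$ for $\mathcal J_1(\phi;A)$ when $A$ is the projection onto $\Theta_\eta$, and we put $J_\eta=0$ if $\eta^2\ne1$.

\section{Comparison of the Kuznetsov formulae}
\subsection{The local statements}
We say that a function $B$ on $(F_v^\times)^2$ \emph{matches} a family $(\phi_m)_{m\in F_v^\times}$ of test functions on $\G_v$ if for all $m,c\in F_v^\times$
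\begin{equation}\label{match}
\hat B(3m/c,c)=|c|^{\frac12}\,|t|\,\gamma(t)^{-1}\psi(2/t)\,O(\phi_m,t),\qquad t=4c/m^3.
\end{equation}
The next two propositions are proved in Sections~\ref{Unr} and~\ref{Ram}. For $v\notin S$, let $G_v(c)$ be $1$ if $v(c)=0$, $g_{-2}(c)^2$ if $v(c)=1$, and $0$ otherwise.

\begin{proposition}[Fundamental lemma]\label{FL}
Let $v\notin S$ and $B=B_{b_v}$. Then $B(\cdot,c)$ extends to a Schwartz function on $F_v$, equal to $\1_\o$ if $c$ is a unit. Both $B(n,c)$ and $\hat B(3n/c,c)$ are bounded by $\1_\o(n)\1_\o(c)$. The function $B$ matches the family $(T_{v(m)})_m$, and
\begin{equation}\label{zerolocal}
\hat B(0,c)=|c|\sum_{\substack{c_1\in F_v^\times/\o^\times\\c_1c_2=c}}G_v(c_1)\overline{G_v(c_2)}\,(c_1,c_2)^2.
\end{equation}
\end{proposition}

\begin{proposition}[Transfer]\label{transfer}
Let $v\in S$ and let $f$ be a Schwartz function on $\GL_2(F_v)$. Then $B_f(\cdot,c)$ and $\hat B_f(0,\cdot)$ are Schwartz on $F_v^\times$. Both $B_f(n,c)$ and $\hat B_f(3n/c,c)$ are bounded by a Schwartz function on $F_v^2$. The function $B_f$ matches a family of Schwartz functions $\phi_m$, of a common level if $v$ is finite, such that
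\begin{enumerate}
\item $\phi_m^\psi([1])=|m/6|^{\frac12}f^\psi(-m)$ and $\phi_m^\psi([-1])=0$,
\item each two-sided derivative of $\phi_m$ has $L^{3/2}$-norm $O_A(|m|^{-1}(1+|m|)^{-A})$.
\end{enumerate}
The construction is linear in $f$, and the bounds depend continuously on $f$.
\end{proposition}

Now let $f$ be a Schwartz function on $\GL_2(F_S)$. Applying Proposition~\ref{transfer} to $f|\det|^{-s}$, one place at a time, we get a family $(\phi_m)_{m\in F_S^\times}$. We define
\begin{equation}\label{fprime}
f'_s=\int_{F_S^\times}\phi_m\,\omega(m)|m|^{2s-\frac12}\,d^\times m.
\end{equation}
By (2), the integral converges in $\CC$ for $\Re(s)>\frac34$. It is holomorphic there, with polynomial growth in vertical strips.

\subsection{The identity}
Put $G(c)=\prod_{v\notin S}G_v(c)$. For a unitary character $\nu$ of $F_S^\times/\o_S^{\times3}$, let
$$D(u,\nu)=\sum_{c\in(\o_S\setminus0)/\o_S^{\times3}}G(c)\nu(c)|c|_S^{-u}.$$
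These are series of the type introduced by Kubota. We include a proof of the little that we need about them.

\begin{lemma}\label{Kubota}
The function $D(u,\nu)$ is holomorphic for $\Re(u)>\frac56$, with polynomial growth in vertical strips.
\end{lemma}
\begin{proof}
By the unit theorem there is a smooth function $U$ on $F_S^\times$, with bounded invariant derivatives, such that $\sum_{\varepsilon\in\o_S^{\times3}}U(\varepsilon c)=1$ for $|c|_S\ge1$. We may take it supported in the product of a compact set with the ray $[1,\infty)$ at one complex place. For $v\notin S$ and $t\in\p$ we have $O_0(T_0,t)=\sum_{a\in(\o/t)^\times}(a,t)\psi(a/t)$. By~(\ref{g2}) it follows that $G_v(c)=|c|^{1/2}\gamma(c)^{-1}O_0(T_0,4c)$ for all $c$. So for $\Re(u)$ large,~(\ref{Kcover}) gives
$$D(u,\nu)=\mathcal J_0(\phi[\Phi];1),\qquad\Phi(4c)=U(c)\nu(c)\gamma_S(c)|c|_S^{-u-\frac12}.$$
By Lemma~\ref{bigcell}, $\phi[\Phi]$ is a holomorphic family in $\CC$, of polynomial growth, as long as $\frac32(\Re(u)+\frac12)>2$.
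\end{proof}

Consider the operator on $\HH$ given by
$$\Lambda(w)=\prod_{v\notin S}\left(1-\omega(\varpi)q^{-w}T+\omega(\varpi)^2q^{-2w}\right)^{-1}.$$
By Proposition~\ref{spectrum} the product converges in norm for $\Re(w)>\frac32$.

\begin{theorem}\label{Thm1}
For $\Re(s)>3$ we have
$$I(s,f)=\mathcal J_1\left(f'_s;\Lambda(2s-\tfrac12)\right)+L^S(4s,\omega^2)Z(s,f).$$
Here $Z(s,f)$ is a finite sum of terms $a(s)D(u,\nu_1)\overline{D(\bar u,\nu_2)}$, where $u=\frac{2s+1}3$ and $a$ is entire, with polynomial growth in vertical strips.
\end{theorem}
\begin{proof}
Let $B$ be the product of $B_S=B_{f|\det|^{-s}}$ and of the $B_{b_v}$ for $v\notin S$. Apply~(\ref{KGL2}) termwise to $f\otimes\bigotimes_{v\notin S}b_v|\det|^s$. The series of Hecke operators converges in norm for $\Re(s)>\frac52$, and we get
\begin{equation}\label{start}
\frac{I(s,f)}{L^S(4s,\omega^2)}=\int_{F_S^\times}f^\psi(z)\omega(z)\,d^\times z+\int_{\A^\times/F^\times}\sum_{n,c\in F^\times}B(z^2n,z^3c)\omega(z)|z|^{2s}\,d^\times z.
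\end{equation}
For fixed $c$, the function $B(\cdot,z^3c)$ is Schwartz on $\A$ and vanishes at $0$. By Poisson summation, the inner sum equals
\begin{equation}\label{Poisson}
|z|^{-2}\sum_{c\in F^\times}\sum_{m\in F}\hat B\left(\frac{3zm}{z^3c},z^3c\right).
\end{equation}
By the bounds in Propositions~\ref{FL} and~\ref{transfer}, both forms of the sum are $O(|z|^{-6})$ as $|z|\to0$ and decay rapidly as $|z|\to\infty$, even with absolute values inside. This justifies all the rearrangements.

Consider first the terms with $m\ne0$. For $z\in\A^\times$ put $\phi_z=\phi_{z_S}\otimes\bigotimes_{v\notin S}T_{v(z)}$. We apply~(\ref{match}) to $(zm,z^3c)$ at every place. The variable $t=4c/m^3$ lies in $F^\times$, so the adelic product of $|t|\gamma(t)^{-1}\psi(2/t)$ is $1$. The summand in~(\ref{Poisson}) is therefore $|z|^{3/2}O(\phi_{zm},t)$. We replace $c$ by $t$ and unfold the sum over $m$. The contribution to~(\ref{start}) is
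$$\int_{\A^\times}\sum_{t\in F^\times}O(\phi_z,t)\,\omega(z)|z|^{2s-\frac12}\,d^\times z.$$
We have $T_k^\psi([1])=\1_{k=0}$ by Lemma~\ref{Whit} below, and $|6|_S=\omega_S(-1)=1$. So by Proposition~\ref{transfer}~(1), the first term on the right of~(\ref{start}) equals
$$\int_{\A^\times}\sum_\pm\phi_z^\psi([\pm1])\,\omega(z)|z|^{2s-\frac12}\,d^\times z.$$
The last two integrands add up to the geometric side of~(\ref{Kcover}). By~(\ref{Tk}) and~(\ref{fprime}), the two integrals add up to $\mathcal J_1(f'_s;\Lambda(2s-\frac12))/L^S(4s,\omega^2)$.

Let $Z(s,f)$ be the contribution of $m=0$. Since $\o_S$ is principal, the $z$-integral reduces to $F_S^\times/\o_S^\times$. Unfolding it, and using~(\ref{zerolocal}) and the product formula, we obtain
$$Z(s,f)=\frac1{[\o_S^\times:\o_S^{\times3}]}\sum_{c_1,c_2\in(\o_S\setminus0)/\o_S^{\times3}}\frac{G(c_1)\overline{G(c_2)}}{|c_1c_2|_S}\,(c_1,c_2)_S^{-2}\,V_s(c_1c_2),$$
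where $V_s(c)=\int_{F_S^\times}\hat B_S(0,z^3c)\omega(z)|z|^{2s-2}d^\times z$. This integral is entire in $s$, of polynomial growth. By homogeneity, $V_s(c)|c|^{(2s-2)/3}$ is a combination of the finitely many characters of $F_S^\times$ whose cube is $\omega_S^{-1}$. Expanding $(c_1,c_2)_S^{-2}$ in cubic characters of $c_1$ and $c_2$ gives the stated form.
\end{proof}

The proof applies to any family $(\phi_m)$ with the properties listed in Proposition~\ref{transfer}.

\subsection{The pole}
\begin{theorem}\label{Thm2}
The function $I(s,f)-r(f)/(s-1)$ is holomorphic for $\Re(s)>\frac78$, with polynomial growth in vertical strips, where
$$r(f)=\tfrac12\zeta^S(2)\Res_{s=1}\zeta^S(s)\cdot J_\omega(f'_1).$$
In particular~(\ref{limit}) holds.
\end{theorem}
\begin{proof}
By Lemma~\ref{Kubota}, $Z(s,f)$ is holomorphic for $\Re(s)>\frac34$, and so is $f'_s$. By Proposition~\ref{spectrum}~(2), the product $\Lambda(2s-\frac12)$ converges in norm on $\HH_0$ when $\Re(2s-\frac12)>\frac54$, that is when $\Re(s)>\frac78$. The space $\Theta_\eta$ contributes
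$$L^S(2s-1,\eta\omega)L^S(2s,\eta\omega)J_\eta(f'_s).$$
This has a pole in our region only if $\eta=\omega$, and then only at $s=1$. All the terms grow polynomially, so~(\ref{limit}) follows by Mellin inversion.
\end{proof}

\section{Individual cuspidal representations}
We now turn to (B). We need one more local statement, which is proved in Section~\ref{Ram}. For $v\notin S$ put
$$\Phi_i(t)=|t|^{-\frac32}\gamma(t)\psi(-2/t)\1_{v(t)=i}.$$

\begin{lemma}\label{germ}
Let $v\notin S$, and let $\LL,\LL'$ be Whittaker functionals on an irreducible genuine unitary representation $\sigma$ of $\G_v$, possibly ramified. Put $J(\phi)=\sum_u\LL(\sigma(\phi)u)\overline{\LL'(u)}$, summed over an orthonormal basis. Then $J(\phi[\Phi_i])$ is independent of $i$ for large $i$.
\end{lemma}

\begin{theorem}\label{Thm3}
Let $\pi$ be cuspidal with central character $\omega$, and unramified outside $S$. Then $L^S(s,\pi,\Ad^3)$ is holomorphic for $\Re(s)>\frac78$, apart from at most a simple pole at $s=1$. If there is a pole, then $\omega$ has order $2$, and $\pi$ is induced from a character of order $3$ of the corresponding quadratic extension.
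\end{theorem}
\begin{proof}
The unramified local factors are holomorphic and non-zero for $\Re(s)>\frac34$, so we may enlarge $S$. As $\pi$ is generic, $J_\pi$ is non-zero on some test function. By~\cite[Theorem~1.1]{BLZZ} and strong multiplicity one, we can replace it by a Schwartz function which has the same action on $\pi$, and which maps the whole $L^2$-space with central character $\omega$ into $\pi$. After enlarging $S$, we obtain $f$ with
$$I(s,f)=L^S(s,\pi,\Ad^3)J_\pi(f),\qquad J_\pi(f)\ne0.$$
Theorem~\ref{Thm2} gives the first claim, and shows that a pole forces $\omega^2=1$.

Assume there is a pole. Fix $v\notin S$, let $\alpha,\beta$ be the Satake parameters of $\pi_v$, and let $\varepsilon=\alpha\beta=\pm1$. We apply Theorem~\ref{Thm2} to $S\cup\{v\}$ and $f\otimes h_j$, with $j\ge1$. Write $\kappa=v(c)$ and $k=v(m)$. By~(\ref{Bhj}) below, the function $B$ attached to $h_j|\det|^{-1}$ is $q^j\1_{v(n)=j}(\1_{\kappa=j}-q^{-1}\1_{\kappa=j+1})$. Hence
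$$\hat B(3m/c,c)=\left(\1_{\kappa=j}-q^{-1}\1_{\kappa=j+1}\right)\left(\1_{k\ge\kappa-j}-q^{-1}\1_{k\ge\kappa-j-1}\right)=:b(k,\kappa).$$
Since $h_j^\psi$ vanishes on scalars, we may use the family $\phi_m=|m|^{-3/2}\sum_\kappa b(k,\kappa)\phi[\Phi_{\kappa-3k}]$ at $v$. Put
$$N_i=J_\omega(f'_1\otimes\phi[\Phi_i]),\qquad Q_i=\sum_{k\ge0}\varepsilon^kN_{i-3k},$$
where $J_\omega$ is taken relative to $S\cup\{v\}$. Comparing residues, we find a constant $C\ne0$ such that
$$C\sum_{i=0}^j\alpha^i\beta^{j-i}=Q_j-\varepsilon q^{-1}Q_{j+3}-\varepsilon q^{-1}Q_{j-2}+q^{-2}Q_{j+1}\qquad(j\ge1).$$
Spaces of Whittaker functionals are finite-dimensional. So by Proposition~\ref{spectrum}~(3), $J_\omega(f'_1\otimes\cdot)$ is a finite combination of the distributions in Lemma~\ref{germ}. Thus $Q_{i+3}-\varepsilon Q_i=N_{i+3}$ is eventually constant. For large $j$, the left hand side above therefore satisfies the recurrence with characteristic polynomial $(X-1)(X^3-\varepsilon)$. It follows that $\alpha$ and $\beta$ are roots of this polynomial.

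Since $\alpha\beta=\varepsilon$, the pair $\{\alpha,\beta\}$ is $\{1,-1\}$, $\{1,1\}$ or $\{e^{2\pi i/3},e^{-2\pi i/3}\}$. These are the conjugacy classes of the symmetric group $S_3\subset\GL_2(\C)$. Consequently $\pi\simeq\pi\otimes\omega$ and
$$L^S(s,\pi\times\pi)=\zeta^S(s)L^S(s,\omega)L^S(s,\pi).$$
The left hand side has at most a simple pole at $s=1$, and $L^S(1,\pi)\ne0$, so $\omega\ne1$. By~\cite{LL}, $\pi$ is induced from a Hecke character of the extension cut out by $\omega$. Its values at almost all split primes are cube roots of unity, so it has order $3$.
\end{proof}

\section{The unramified local integrals}\label{Unr}
In this section $v\notin S$, and we prove Proposition~\ref{FL}. We write $\kappa=v(c)$ and $k=v(m)$.

\subsection{The linear side}
For $e\in\o\setminus0$ let $\Kl(a,e)=\sum_{x\in(\o/e)^\times}\psi((ax+x^{-1})/e)$. This is $1$ if $e$ is a unit, and we set it to be $0$ if $e\notin\o$. By the usual calculation,
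\begin{equation}\label{Bhj}
B_{h_j}(n,c)=|c/n|\Kl(n,c/n)\1_{v(n)=j}.
\end{equation}
If $a\in\p$, then $|e|\Kl(a,e)$ is $1$ for $v(e)=0$, $-q^{-1}$ for $v(e)=1$, and $0$ otherwise. By~(\ref{basic}), $B(n,c)$ is the sum of $q^{l-\kappa}\Kl(n^3\varpi^{-2l},c\varpi^{-l})$ over $0\le l\le v(n)$, $l\neq1$. Therefore
\begin{equation}\label{Bformula}
B(n,c)=|c|\Kl(n^3,c)\1_\o(n)+\1_{\kappa\ge2}\1_{\p^\kappa}(n)-q^{-1}\1_{\kappa\ge3}\1_{\p^{\kappa-1}}(n).
\end{equation}

\begin{lemma}\label{linear}
The quantity $E=|c|^{-1}\hat B(3m/c,c)$ vanishes unless $m,c\in\o$. In that case:
\begin{enumerate}
\item if $\kappa=0$ then $E=1$,
\item if $\kappa=1$ then $E=q^{-1}\sum_{n\in\F_q}\sum_{x\in\F_q^\times}\psi((n^3x+x^{-1}+3mn)/c)$, which for $m\in\p$ equals $g_2(c)^2+g_{-2}(c)^2$,
\item if $\kappa\ge2$ then $E=1+\psi(m^3/c)$ for $m\in\o^\times$, and $E=\1_{\kappa=2}$ for $m\in\p$.
\end{enumerate}
\end{lemma}
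\begin{proof}
The function~(\ref{Bformula}) vanishes for $\kappa<0$ and is periodic in $n$ modulo $c$. This gives the support, (1), and the first part of (2). The second part follows from
$$\sum_n\psi(n^3x/c)=q^{\frac12}\sum_\pm\chi^{\mp2}(x)g_{\pm2}(c).$$

Let $\kappa\ge2$. The last two terms of~(\ref{Bformula}) contribute $1-\1_{\kappa\ge3}\1_\p(m)$ to $E$. The first term is supported on units. After the substitution $n=ad$, $x^{-1}=ad^2$, it contributes
$$q^\kappa\iint_{(\o^\times)^2}\psi\left(ad(a+d+3m)/c\right)\,da\,dd.$$
Only the residue classes on which the gradient vanishes modulo $\p$ matter, and this means $a\equiv d\equiv-m$. So we get $0$ if $m\in\p$. If $m$ is a unit, put $a=m(x-1)$ and $d=m(y-1)$. Then
\begin{equation}\label{phase}
ad(a+d+3m)=m^3\left(1-(x^2+xy+y^2)+xy(x+y)\right),
\end{equation}
and Lemma~\ref{SP} gives $\psi(m^3/c)$.
\end{proof}

The bounds in Proposition~\ref{FL} are now clear. So is~(\ref{zerolocal}): since $G_v(cu)=(c,u)^2G_v(c)$ for units $u$, the sum there equals $1$, $G_v(c)+\overline{G_v(c)}$, $1$ for $\kappa=0,1,2$ respectively, and vanishes otherwise.

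\subsection{Hecke operators on the cover}
For $\phi$ in the Hecke algebra put $W_\phi(t)=|t|\phi^\psi(\aa_t)$. This vanishes for $|t|<1$, and $W_\phi(tu)=(u,t)W_\phi(t)$ for units $u$.

\begin{lemma}\label{action}
For $|t|\ge1$ we have
$$W_{\phi*T}(t)=\gamma(t)\sum_{r=\varpi^{\pm3}}\frac{W_\phi(tr)}{\gamma(tr)}+q^{-3}\sum_r(t,r)W_\phi(tr)\int_{|a|=q^3}\frac{(-r,a)}{\gamma(a)}\psi\left(\frac{-a}{rt^2}\right)da,$$
where in the second sum $r$ runs over any elements of valuations $-2,\dots,2$.
\end{lemma}
\begin{proof}
We have $(\phi*T)^\psi(\aa_t)=\sum_h\phi^\psi(\aa_t[h])\overline{T([h])}$, where $h$ runs over the matrices whose largest entry has absolute value $q^3$, modulo $\SL_2(\o)$ on the right. We take $h=\nn(x)\ww_r=\mat{xr}{-1/r}r{}$, with $|v(r)|\le3$ and $x$ modulo $r^{-2}\o$. By~(\ref{rel}),
$$|t|\phi^\psi(\aa_t[h])=|r|^{-1}\psi(-x/t^2)(t,r)W_\phi(tr).$$
For $r=\varpi^3$ there is one coset, and for $r=\varpi^{-3}$ there are $q^6$. They all have $x\in\o$ and $\overline{T([h])}=q^{-3}\gamma(r)^{-1}$. Since $r$ is a cube, $(t,r)/\gamma(r)=\gamma(t)/\gamma(tr)$, and we get the first sum.

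For $|v(r)|\le2$, the entry $a=xr$ has $|a|=q^3$. The cocycle gives
$$\bar\nn(r/a)\,\aa_{1/a}\,\nn(-1/(ra))=(h,(a,-r)).$$
Hence $\overline{T([h])}=q^{-3}(-r,a)\gamma(a)^{-1}$. The sum over $x$ is $|r|\int da$, and we get the second sum.
\end{proof}

\begin{remark}\label{Satake}
For $|v(r)|\le2$, the function $(-r,a)/\gamma(a)$ transforms under $\o^\times$ by a non-trivial tame character. So if $\psi$ is replaced by $1$ in the integral, the second sum vanishes. Applied to the conjugate of a function satisfying~(\ref{exponent}), the same calculation therefore gives $\lambda_v=\eta(\varpi)+\eta(\varpi)^{-1}$.
\end{remark}

If $v(t)\equiv1\bmod3$, write $t=p/m^3$ with $v(p)=1$, and put
$$\theta(t)=\gamma(t)\,g_{-1}(p)/\gamma(p)=\gamma(m)(p,m)^3g_{-1}(p).$$
This has modulus $1$. It is well defined because $g_{-1}(p)/\gamma(p)$ is invariant under cubes of units.

\begin{lemma}\label{Whit}
For $k\ge0$ we have
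$$W_{T_k}(t)=\gamma(t)\1_{v(t)=-3k}+\1_{k\ge1}\,q^{-\frac12}\theta(t)\1_{v(t)=1-3k}.$$
\end{lemma}
\begin{proof}
Let $A_k=\gamma\1_{v(t)=-3k}$ for $k\ge0$, and $C_k=\theta\1_{v(t)=1-3k}$ for $k\ge1$, both being $0$ for smaller $k$. We apply the operator of Lemma~\ref{action} to these functions. The first sum sends $A_k$ to $A_{k+1}+A_{k-1}$, and $C_k$ to $C_{k+1}+C_{k-1}$.

By Remark~\ref{Satake}, the integral in the second sum is a Gau{\ss} sum, which vanishes unless $|t|\,|tr|=q^2$. In view of the supports, there are two cases. If $|t|=q^2$, take $r=1/t$ and $a=-ty$. The term becomes
$$q^{-1}W_\phi(1)\int_{|y|=q}(y,-t)\gamma(ty)\psi(y)\,dy.$$
Write $t=p/m^3$ and $y=u/p$. Then $(y,-t)\gamma(ty)=\bar\chi(u)\gamma(m)(p,m)^3$, so the integral is $q^{1/2}\theta(t)$. If $t=1$ and $|r|=q^2$, the substitution $a=ry$ gives $q^{-1}W_\phi(r)$ times the complex conjugate of this integral, taken at $r$.

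Thus the second sum sends $A_0$ to $q^{-1/2}C_1$ and $C_1$ to $q^{-1/2}A_0$, and it kills the other functions. It follows that the functions $W_k=A_k+q^{-1/2}C_k$ satisfy
$$TW_0=W_1,\qquad TW_1=W_2+(1+q^{-1})W_0,\qquad TW_k=W_{k+1}+W_{k-1}\quad(k\ge2).$$
This is the recursion~(\ref{Tk}), and $W_{T_0}=W_0$.
\end{proof}

\subsection{The comparison}
By~(\ref{match}), it remains to prove that for $m\in\o\setminus0$ and $t=4c/m^3$,
\begin{equation}\label{goal}
E=q^{\kappa/2}\gamma(t)^{-1}\psi(2/t)\,|t|O(T_k,t).
\end{equation}

\subsubsection{The case $k=0$}
Here $O(T_0,t)$ is $0$ for $\kappa<0$ and $1$ for $\kappa=0$. For $\kappa\ge1$,
$$O(T_0,t)=\sum_{d\in(\o/t)^\times}(t,d)\psi\left((d+d^{-1})/t\right).$$
If $\kappa=1$, replace $(n,x)$ by $(m^2n,x/m^3)$ in Lemma~\ref{linear}~(2). Then~(\ref{goal}) is Lemma~\ref{finite} for $e(x)=\psi(x/t)$. If $\kappa\ge2$, only $d\equiv\pm1$ contribute. Since $(t,-1)\gamma(-t)=\gamma(t)$, Lemma~\ref{SP} gives
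$$O(T_0,t)=q^{\kappa/2}\gamma(t)\left(\psi(2/t)+\psi(-2/t)\right).$$
So the right hand side of~(\ref{goal}) is $\psi(4/t)+1=E$.

\subsubsection{The case $k\ge1$}
Put $W=W_{T_k}$. Applying~(\ref{rel}) to $\ww_t\nn(y)$, and noting that $(1/y,ty)=(-t,y)$, we find
$$|t|O(T_k,t)=W(t)+\int_{|y|>1}(-t,y)W(ty)\psi\left(y+\frac1{t^2y}\right)\frac{dy}{|y|}.$$
On the support we have $|ty|\ge q^2$. If $|y|\ge q^2$, translating $y$ by $x\in\p^{-1}$ multiplies the integrand by $\psi(x)$, so this range contributes $0$. If $|y|=q$ then $1/(t^2y)\in\o$. Writing $y=u/p$, for any $p$ of valuation $1$, we obtain
\begin{equation}\label{Ok}
|t|O(T_k,t)=W(t)+q^{-\frac12}g_1(p)(p,-t)W(t/p).
\end{equation}
By Lemma~\ref{Whit} this vanishes unless $\kappa\in\{0,1,2\}$, and in these cases $\psi(2/t)=1$.

If $\kappa=0$, then~(\ref{Ok}) equals $\gamma(t)$, and both sides of~(\ref{goal}) are $1$.

If $\kappa=1$, take $p=4c$. Then $(p,-t)\gamma(t/p)=\gamma(t)/\gamma(p)$. So the right hand side of~(\ref{goal}) is $(g_{-1}(p)+g_1(p))/\gamma(p)$, which equals $E$ by~(\ref{g2}).

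If $\kappa=2$, write $4c=p^2u$ with $u$ a unit. Then $(p,-t)=\chi(-u)(p,m)^3$, and $\theta(t/p)=\gamma(m)(pu,m)^3\bar\chi(u)g_{-1}(p)$. So~(\ref{Ok}) equals $q^{-1}\gamma(m)(u,m)^3=q^{-1}\gamma(t)$, and both sides of~(\ref{goal}) are $1$. This completes the proof of Proposition~\ref{FL}.

\section{The ramified and Archimedean local integrals}\label{Ram}
\subsection{Proof of Proposition~\ref{transfer}}
As usual for Kloosterman integrals (compare~\cite{Jac}), the point is to match the behaviour as $c\to0$.

\begin{lemma}\label{shape}
There are Schwartz functions $H_1$ on $F_v^\times\times F_v$ and $H_2$ on $F_v\times F_v^\times$ such that
$$\hat B_f(3m/c,c)=|c/m|\psi(m^3/c)H_1(m,c)+H_2(m,c),\qquad H_1(m,0)=|3|^{-\frac12}f^\psi(-m).$$
\end{lemma}
\begin{proof}
Use a partition of unity in the variable $g_{11}g_{22}/\det g$ which separates the values $0$ and $1$. This reduces us to the cases where $f$ is Schwartz on $\{g_{21}\ne0\}$ or on $\{g_{22}\ne0\}$. In the first case $B_f$ is Schwartz on $(F_v^\times)^2$, and we take $H_1=0$.

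In the second case, we use the entries $b=g_{12}$ and $d=g_{22}$ as integration variables in $B_f$. This gives
\begin{equation}\label{Bh}
B_f(n,c)=\int h(n/d,d,c)\,\psi\left(\frac nc\left(\frac nd+d\right)\right)\frac{dd}{|d|},
\end{equation}
where
$$h(a,d,c)=|ad|^{-\frac12}\int f\left(\mat{a+bc/(ad^2)}{b}{c/(ad)}{d}\right)\psi(b/d)\,db.$$
The function $h$ is Schwartz on $(F_v^\times)^2\times F_v$, and $h(a,a,0)=f^\psi(a)$. Putting $n=ad$, we get
$$\hat B_f(3m/c,c)=\iint h(a,d,c)\psi\left(ad(a+d+3m)/c\right)\,da\,dd.$$
Split this integral with a fixed cutoff in $(a/m,d/m)$ around $(-1,-1)$. By~(\ref{phase}) and Lemma~\ref{SP} with $u=c/m^3$, the part near this point has the form of the first term. On the remaining part, the gradient of $ad(a+d+3m)$ is
$$\left(d(2a+d+3m),\ a(a+2d+3m)\right),$$
which has size $\gg\min(|a|,|d|)\max(|a|,|d|,|m|)$. By non-stationary phase, this part and its derivatives decay rapidly as $c\to0$ or $m\to\infty$. So it has the form $H_2$.
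\end{proof}

The first assertions of Proposition~\ref{transfer} follow from this lemma and~(\ref{Bh}). We now construct $\phi_m$. Fix a test function $\phi_*$ supported close to $\mu_6$, with $\phi_*^\psi([1])=1$. The change of variables used in~(\ref{Bh}) writes $|t|O(\phi_*,t)$ as an integral of $\psi((d+d^{-1})/t)$ against a smooth amplitude supported near $d=1$. By Lemma~\ref{SP},
$$O(\phi_*,t)=|2t|^{-\frac12}\gamma(t)\psi(2/t)h_*(t),$$
with $h_*$ smooth on $F_v$ and $h_*(0)=1$. Multiply $H_1$ by a cutoff in $t=4c/m^3$ which is $1$ near $0$, and absorb the rest into $H_2$. We may then assume that $|h_*(t)|\gg1$ on the support of $H_1$. Denoting by $t$ the lower left entry of $g$, and writing $c=m^3t/4$, define
$$\phi_m(g)=|m/2|^{\frac12}\frac{H_1(m,c)}{h_*(t)}\phi_*(g)+\phi[\Psi_m](g),\qquad\Psi_m(t)=\frac{\gamma(t)\psi(-2/t)}{|t|\,|c|^{1/2}}H_2(m,c).$$
Then~(\ref{match}) and property (1) follow from Lemma~\ref{shape}.

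The first term of $\phi_m$ has fixed compact support in $g$ and is Schwartz in $m\in F_v^\times$, so it satisfies (2). For the second term,
$$\int|\Psi_m(t)|^{\frac32}|t|^2\,d^\times t\ll|m|^{-\frac32}\int|H_2(m,c)|^{\frac32}|c|^{-\frac14}\,d^\times c\ll_A|m|^{-\frac32}(1+|m|)^{-A}.$$
Since $1/t=m^3/(4c)$, the operators $D$ of Lemma~\ref{bigcell} only replace $H_2$ by another Schwartz function. At a finite place, $1/t$ is bounded on the support of $\Psi_m$ uniformly in $m$, so the same lemma gives a common level. This proves Proposition~\ref{transfer}.

\subsection{Proof of Lemma~\ref{germ}}
Integrals over $F_v$ are understood here as limits of integrals over large balls. The integral
$$\int\langle\sigma(\nn(y))u,u'\rangle\psi(-y)\,dy$$
stabilises, because the matrix coefficient is invariant when $y$ is multiplied by a unit close to $1$. It defines a Hermitian form on the finite-dimensional twisted Jacquet module. For $u=u'$ it is a positive multiple of $\|\int\sigma(\nn(y))u\,\psi(-y)\,dy\|^2$, taken over a large ball, so the form is definite. Hence $\LL'$ is given by pairing with some $u'$. Writing $W(g)=\LL(\sigma(g)u')$, we obtain up to a constant factor
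$$J(\phi[\Phi_i])=\int\Phi_i(t)j(t)|t|^2\,d^\times t,\qquad j(t)=\int W([\ww_t]\nn(y))\psi(-y)\,dy.$$
For $|y|$ large, $\bar\nn(1/y)$ fixes $u'$ and we apply~(\ref{rel}). For the remaining $y$, both $W([\ww_t]\nn(y))$ and $W(\aa_{ty})$ vanish once $t$ is small. With $d=ty$ we get, for small $t$,
$$j(t)=|t|^{-1}\int(d,-t)W(\aa_d)\psi\left(-(d+d^{-1})/t\right)\,dd.$$
The amplitude is invariant under a fixed open subgroup of $F_v^\times$. So the integral stabilises locally uniformly in $t$, and for small $t$ only neighbourhoods of $d=\pm1$ contribute. By Lemma~\ref{SP} and the relation $(t,-1)\gamma(t)=\gamma(t)^{-1}$, there are constants $A,A'$ such that
$$j(t)=|t|^{-\frac12}\gamma(t)^{-1}\left(A\psi(2/t)+A'\psi(-2/t)\right).$$
For large $i$ we conclude that $J(\phi[\Phi_i])=\int_{v(t)=i}(A+A'\psi(-4/t))\,d^\times t=A$. \qed

\begin{thebibliography}{BLZZ}
\bibitem[Alt]{Alt} S.~A. Altu\u{g}, \emph{Beyond endoscopy via the trace formula III: the standard representation}, J. Inst. Math. Jussieu 19 (2020).
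\bibitem[BLZZ]{BLZZ} R. Beuzart-Plessis, Y. Liu, W. Zhang and X. Zhu, \emph{Isolation of cuspidal spectrum, with application to the Gan-Gross-Prasad conjecture}, Ann. of Math. 194 (2021).
\bibitem[BGH]{BGH} D. Bump, D. Ginzburg and J. Hoffstein, \emph{The symmetric cube}, Invent. Math. 125 (1996).
\bibitem[Che]{Che} Y. Cheng, \emph{Beyond endoscopy for the symmetric square representation: the simple trace formula case}, arXiv:2607.25383.
\bibitem[CI]{CI} J.~B. Conrey and H. Iwaniec, \emph{The cubic moment of central values of automorphic $L$-functions}, Ann. of Math. 151 (2000).
\bibitem[Cow]{Cow} M. Cowling, \emph{The Kunze-Stein phenomenon}, Ann. of Math. 107 (1978).
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem[DW]{DW} T. Deng and D. Wu, \emph{A trace formula derivation of the functional equation for symmetric square $L$-functions}, arXiv:2606.15729.
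\bibitem[DI]{DI} W. Duke and H. Iwaniec, \emph{A relation between cubic exponential and Kloosterman sums}, Contemp. Math. 143 (1993).
\bibitem[Fli]{Fli} Y. Flicker, \emph{Automorphic forms on covering groups of $\GL(2)$}, Invent. Math. 57 (1980).
\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).
\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{Cubic correspondences arising from $G_2$}, Amer. J. Math. 119 (1997).
\bibitem[Her]{Her} P.~E. Herman, \emph{Beyond endoscopy for the symmetric cube $L$-function}, arXiv:1101.3580.
\bibitem[HS]{HS} B. Huang and A. S\"odergren, \emph{The first moment of symmetric cube $L$-functions}, arXiv:2611.32350.
\bibitem[Jac]{Jac} H. Jacquet, \emph{Kloosterman integrals for $\GL(2,\R)$}, Pure Appl. Math. Q. 1 (2005).
\bibitem[KP]{KP} D. Kazhdan and S.~J. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).
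\bibitem[KS]{KS} H. Kim and F. Shahidi, \emph{Symmetric cube $L$-functions for $\GL_2$ are entire}, Ann. of Math. 150 (1999).
\bibitem[Kub]{Kub} T. Kubota, \emph{On automorphic functions and the reciprocity law in a number field}, Kinokuniya, Tokyo, 1969.
\bibitem[LL]{LL} J.-P. Labesse and R.~P. Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. 31 (1979).
\bibitem[Lan]{Lan} R.~P. Langlands, \emph{Beyond endoscopy}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem[LP]{LP} R. Livn\'e and S.~J. Patterson, \emph{The first moment of cubic exponential sums}, Invent. Math. 148 (2002).
\bibitem[MR]{MR} Z. Mao and S. Rallis, \emph{On a cubic lifting}, Israel J. Math. 112 (1999).
\bibitem[Neb]{Neb} C. Nebbia, \emph{Groups of isometries of a tree and the Kunze-Stein phenomenon}, Pacific J. Math. 133 (1988).
\bibitem[Sak]{Sak} Y. Sakellaridis, \emph{Transfer operators and Hankel transforms between relative trace formulas, II: Rankin-Selberg theory}, Adv. Math. 394 (2022).
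\bibitem[Sar]{Sar} P. Sarnak, \emph{Comments on Robert Langlands' lecture ``Endoscopy and beyond''}, letter to R.~P. Langlands, April 2001.
\bibitem[Ven]{Ven} A. Venkatesh, \emph{``Beyond endoscopy'' and special forms on $\GL(2)$}, J. Reine Angew. Math. 577 (2004).
\bibitem[Wei]{Wei} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).
\end{thebibliography}
\end{document}
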